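\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\vol}{\operatorname{Vol}}
\newcommand{\cp}{\operatorname{cap}}
\newcommand{\madm}{m_{\mathrm{ADM}}}
\newcommand{\gsch}{g_{\mathrm{Sch}}}
\newcommand{\geuc}{g_{\mathrm{euc}}}
\newcommand{\Msch}{M_{\mathrm{Sch}}}
\newcommand{\AF}{\mathrm{AF}^{\partial}_n}
\newcommand{\En}{\mathcal{E}}
\newcommand{\Sc}{\mathrm{R}}

\begin{document}

\title[Sharp near-equality of Penrose]{Sharp near-equality estimates for the
Penrose Inequality in all dimensions without symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
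Lee and Sormani showed that a rotationally symmetric manifold which nearly
saturates the Penrose Inequality is Lipschitz close to a Schwarzschild space
with a cylinder attached. We treat manifolds with no symmetry, in every
dimension $n\ge3$. If the ratio of the two sides of the inequality is at most
$1+\delta$, and $\delta\le c_n\epsilon^3$, then an exterior region of the
manifold lies within Lipschitz Distance $\epsilon$ of a Schwarzschild space
from which a set of relative boundary area at most
$C_n(\delta/\epsilon^3)^{(n-1)/(n-2)}$ has been removed. As $\delta\to0$, this
bound is optimal up to the dimensional constant. In particular, Dong's
three-dimensional Gromov--Hausdorff stability of exterior regions holds in all
dimensions.
\end{abstract}

\maketitle

\section{Introduction}

Let $(M^n,g)$ be complete and asymptotically flat, with nonnegative scalar
curvature and an outer-minimizing minimal boundary. The Riemannian Penrose
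Inequality bounds its mass from below:
\begin{equation}\label{penrose}
\madm\ge\frac12\left(\frac{|\partial M|}{\omega}\right)^{\frac{n-2}{n-1}},
\end{equation}
where $\omega$ is the area of the unit sphere in $\R^n$. Only the exterior
Schwarzschild spaces $\Msch(m)$ give equality. In this article we measure how
far $M$ can be from one of these spaces when the two sides nearly agree.

In dimension three, \eqref{penrose} is due to G.\ Huisken and T.\ Ilmanen
\cite{HI} for connected boundary and to H.\ Bray \cite{Bray} in general. Bray
and D.\ Lee \cite{BL} proved it for $n\le7$. Y.\ Bi and J.\ Zhu \cite{BZ}
recently proved it for all $n$, after S.\ Brendle and Y.\ Wang \cite{BW} had
carried the Schoen--Yau proof \cite{SY1} of the Positive Mass Theorem to all
dimensions.

Near-equality was studied by Lee and C.\ Sormani \cite{LS}. Under rotational
symmetry, they proved that $M$ is close in Lipschitz Distance to a
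Schwarzschild space with a round cylindrical neck. They also showed that
without symmetry, thin wells make this false. Later results concern
spherically symmetric initial data \cite{Schaal} and regions foliated by a
well controlled inverse mean curvature flow \cite{Allen}. The strongest general
result we know is C.\ Dong's \cite{Dong}. For $n=3$, he proved that once the
neck and a set with small boundary area are discarded, the remainder converges
to Schwarzschild space in the pointed measured Gromov--Hausdorff sense. His
theorem gives no rate. It builds on the stability theorem of Dong and A.\ Song
\cite{DS} for the Positive Mass Theorem, which G.\ Wang and Y.\ Zhang
\cite{WZ} have extended, in quantitative form, to all dimensions.

We prove a Lipschitz estimate which needs neither symmetry nor a restriction on
the dimension, and we find its sharp rate. Two definitions are needed.

\begin{defn}
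For $n\ge3$, let $\AF$ consist of the smooth, connected, complete,
asymptotically flat $n$-manifolds with one end and with nonnegative integrable
scalar curvature, whose boundary is compact, nonempty, and has mean curvature
$H\le0$ for the normal pointing into $M$. Let $A(M)$ be the infimum of the
areas of hypersurfaces separating $\partial M$ from infinity, and put
$m_0(M)=\frac12(A(M)/\omega)^{\frac{n-2}{n-1}}$.
\end{defn}

The boundary may be disconnected. If it is outer-minimizing, then
$A(M)=|\partial M|$, and $m_0$ is the right side of \eqref{penrose}.

\begin{defn}
An \emph{$\epsilon$-chart} for $M\in\AF$ is a pair $(Z,\Phi)$ as follows. The
set $Z\subset\Msch(m_0)$ is bounded and relatively open, its complement is
connected, and its relative boundary $\partial Z$ is a smooth hypersurface
transverse to the horizon. The map $\Phi:\Msch(m_0)\setminus Z\to M$ is a
smooth embedding, its image is closed and has bounded complement, and
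\[
e^{-\epsilon}\gsch\le\Phi^*g\le e^{\epsilon}\gsch .
\]
\end{defn}

With their length metrics, the domain and the image of $\Phi$ are then at
Lipschitz Distance at most $\epsilon$. The area $|\partial Z|$ controls the
size of $Z$: radial projection and the isoperimetric inequality give
\begin{equation}\label{Zsize}
|Z\cap\partial\Msch|\le|\partial Z|,\qquad
\vol(Z)\le C_n|\partial Z|^{\frac n{n-1}}.
\end{equation}

\begin{thm}\label{thm-main}
For each $n\ge3$ there are constants $c_n,C_n>0$ with the following property.
Let $0<\epsilon\le1$ and $0<\delta\le c_n\epsilon^3$. If $M\in\AF$ satisfies
$\madm\le(1+\delta)m_0$, then $M$ has an $\epsilon$-chart with
\begin{equation}\label{main}
|\partial Z|\le C_n\left(\frac{\delta}{\epsilon^3}\right)^{\frac{n-1}{n-2}}A(M).
\end{equation}
\end{thm}

The power of $\delta$ is optimal, and so is the dependence of its coefficient
on $\epsilon$.

\begin{thm}\label{thm-sharp}
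For each $n\ge3$ there is $c_n>0$ with the following property. Let
$0<\epsilon\le c_n$, and let $\delta>0$ be small enough in terms of $n$ and
$\epsilon$. Then there is $M\in\AF$, with outer-minimizing minimal boundary and
$\madm\le(1+\delta)m_0$, all of whose $\epsilon$-charts satisfy
\[
|\partial Z|\ge c_n\left(\frac{\delta}{\epsilon^3}\right)^{\frac{n-1}{n-2}}A(M).
\]
\end{thm}

Theorem~\ref{thm-main} has the following consequence, which for $n=3$ is
contained in \cite{Dong}.

\begin{cor}\label{cor-GH}
Let $M_j\in\AF$, and suppose $\madm(M_j)$ and $m_0(M_j)$ both tend to $m>0$.
There are closed connected sets $E_j\subset M_j$ with bounded complement and
with boundary $\Sigma_j\cup\Sigma_j'$, such that
$|\Sigma_j|\to|\partial\Msch(m)|$ and $|\Sigma_j'|\to0$, and such that $E_j$,
with its length metric and any base point in $\Sigma_j$, converges to
$\Msch(m)$ in the pointed measured Gromov--Hausdorff sense.
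\end{cor}

Our plan follows Dong's: pass the neck by a conformal flow, double the manifold
to obtain a conformal metric of small mass, and identify the conformal factor.
Two new ingredients produce the sharp rate. First, Bray's flow only detects the
difference between mass and capacity, and this is small for any collection of
widely separated black holes. We use a modified flow, driven by a \emph{mixed
capacity} which does detect a second black hole. Second, we identify the
conformal factor using the reflection of the double and a Korn inequality. This
gives a linear estimate, and it replaces the three-dimensional level set
argument of \cite{Dong}.

Section~\ref{sec-basic} collects the results that we use, including those from
the preprints \cite{BZ,BW,WZ}. Theorem~\ref{thm-main} is proved in
Section~\ref{sec-lip} and Corollary~\ref{cor-GH} in Section~\ref{sec-GH}. The
last section contains the examples for Theorem~\ref{thm-sharp} and describes
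what remains open.

\section{Basic facts about $\AF$}\label{sec-basic}

\subsection{Area and capacity}

Positive constants $c,C$ depend only on $n$, unless a subscript shows a further
dependence. Put $p=\frac{2(n-1)}{n-2}>2$ and $2^*=\frac{2n}{n-2}=2(p-1)$. By
scaling, it is enough to consider the model
\[
\Msch=\Msch(2)=\{|x|\ge1\},\qquad \gsch=(1+|x|^{2-n})^{\frac4{n-2}}\geuc,
\]
whose horizon has area $A_0=2^p\omega$. If $\Theta\ge0$ is locally Lipschitz on
$\R^n$ or on $\{|x|\ge1\}$ and tends to $0$ at infinity, the Sobolev and
Cauchy--Schwarz inequalities give, for $s>0$,
\begin{equation}\label{sob}
|\{\Theta>s\}|\le C\left(\frac{\|\nabla\Theta\|_2}{s}\right)^{2^*},\qquad
\frac1s\int_{\{\Theta>s\}}|\nabla\Theta|\le
C\left(\frac{\|\nabla\Theta\|_2}{s}\right)^{p}.
\end{equation}

Let $M\in\AF$. By the coarea formula, $A(M)$ is the infimum of
$\int_M|\nabla\beta|$ over compactly supported Lipschitz $\beta$ with
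$\beta\ge1$ on $\partial M$. One may equally allow $BV$ functions which are
Lipschitz near $\partial M$. Write
\[
\En(\psi)=\frac1{(n-2)\omega}\int_M|\nabla\psi|^2,\qquad \cp(M)=\En(\phi),
\]
where $\phi$ is harmonic, equals $1$ on $\partial M$, and tends to $0$ at
infinity. By the Hopf lemma, $(1+t\phi)^{4/(n-2)}g$ has $H<0$ for every $t>0$.

We use the Positive Mass Theorem, which says that a complete asymptotically
flat manifold without boundary and with nonnegative integrable scalar curvature
has nonnegative mass \cite{SY1,BW}. We use the Penrose Inequality in the
following form.

\begin{thm}[\cite{Bray,BL,BZ}]\label{thm-RPI}
If $M\in\AF$ has $H<0$, then $\madm(M)\ge m_0(M)$.
\end{thm}

This is \cite[Theorem 1.2]{BZ}, applied to the exterior of the outermost
area-minimizing enclosure of $\partial M$. That enclosure lies in the interior
of $M$ because $H<0$.

\subsection{Doubling}\label{sec-double}

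Call $M\in\AF$ \emph{regular} if its double is a smooth Riemannian manifold
whose ends are conformally flat and scalar flat near infinity. The following
approximation is standard. For $(M,g)\in\AF$ and $\eta>0$ there is a regular
metric on $M$ which lies between $e^{-\eta}g$ and $e^\eta g$ and whose mass is
within $\eta$ of that of $g$. It is obtained by smoothing the corner of the
double and modifying the ends, both symmetrically; see \cite{Bray,Miao,BL}.

Let $M$ be regular, and let $\sigma$ be the reflection of its double. We recall
a construction from \cite{BM,Bray}. Extend $\phi$ harmonically by
$\phi\circ\sigma=2-\phi$. The metric $h=(1-\phi/2)^{4/(n-2)}g$ extends smoothly
to the manifold $X$ obtained by closing the second end with a point $o$. It has
$\Sc_h\ge0$ and mass $\madm(M)-\cp(M)$. So the Positive Mass Theorem and
approximation give
\begin{equation}\label{masscap}
\cp(M)\le\madm(M)\qquad\text{for all }M\in\AF.
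\end{equation}
Put
\[
V=\frac{\phi}{2-\phi},\qquad \bar V=\min\{V,1\},\qquad w=V^{-\frac2{n-2}}.
\]
Then $V$ is positive and $h$-harmonic with a pole at $o$, and $M=\{V\le1\}$.
Moreover
\begin{equation}\label{double}
g=(1+V)^{\frac4{n-2}}h,\qquad \phi=\frac{2V}{1+V},\qquad \sigma^*h=w^{-2}h .
\end{equation}
The flux of $-\nabla V$ at infinity and the integral
$\int_X|\nabla\bar V|_h^2\,dv_h$ both equal $\frac12(n-2)\omega\cp(M)$.

\subsection{Graphical coordinates}

The next proposition puts the estimates of Wang and Zhang \cite{WZ} in the form
that we need. The first paragraph of the proof is their argument.

\begin{prop}\label{prop-chart}
Let $(X,h)$ be as above, with mass $\mu$, and let $0<\epsilon_0\le\frac12$.
There are a locally Lipschitz function $\theta:\R^n\to[0,1]$ tending to $0$ at
infinity, and a smooth embedding $F$ of $G=\{\theta<1\}$ onto a neighborhood of
infinity in $X$, such that the matrix $h=F^*h$ satisfies
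\[
|h-I|\le\epsilon_0\theta,\qquad
\int_{\R^n}|\nabla\theta|^2+\int_G|\partial h|^2\le C_{\epsilon_0}\,\mu .
\]
Subsets of $G$ which are closed in $\R^n$ have closed images in $X$.
\end{prop}

\begin{proof}
By \cite[Theorem 3.1 and Lemma 3.3]{WZ}, there are $s=s(n)\in(0,1]$ and smooth
solutions $u_1,\dots,u_n$ of the minimal graph equation on $X$ with
\[
u_a=sx^a+b_a+O_3(r^{2-n+1/4}),\qquad |\partial^jb_a|\le C_j\,\mu\, r^{3-n-j}
\]
on the end. (Their manifolds are oriented, but the proof of this statement, by
barriers and exhaustion, does not use the orientation.) Fix $a$, and put
$\bar h=h+du_a^2$, $\eta=(1+|du_a|^2)^{-1/2}$ and
$\tilde h=\eta^{2/(n-1)}\bar h$. The Gauss equation and the Jacobi equation for
$\eta$ give the Schoen--Yau identity \cite{SY2}, \cite[Section 4]{WZ}:
\[
\Sc_{\tilde h}=\eta^{-\frac2{n-1}}\Big(\Sc_h+|\eta\nabla_h^2u_a|_{\bar h}^2
+\tfrac n{n-1}|d\log\eta|_{\bar h}^2\Big).
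\]
This is nonnegative and integrable. After a fixed linear change of coordinates,
$\tilde h$ is asymptotically flat with
$|\partial\tilde h|\le C\mu r^{1-n}+o(r^{1-n})$, so its mass is at most $C\mu$.
Choose $0<v_a\le1$, tending to $1$ at infinity, so that
$v_a^{4/(n-2)}\tilde h$ is scalar flat. The mass of this metric is
\[
\madm(\tilde h)-\frac1{2(n-1)\omega}\int_X
\Big(\tfrac{4(n-1)}{n-2}|\nabla v_a|^2_{\tilde h}+\Sc_{\tilde h}v_a^2\Big)dv_{\tilde h},
\]
and it is nonnegative. Hence
\begin{equation}\label{WZ}
\int_{\{|du_a|\le2,\ v_a\ge1/2\}}\big(|\nabla v_a|^2+|\nabla^2u_a|^2\big)\,dv_h\le C\mu .
\end{equation}

Let $y=(u_1,\dots,u_n)/s$. This map is proper, and it is one-to-one over a
neighborhood of infinity. For a large $K=K(n,\epsilon_0)$ put
\[
\vartheta=K\Big(\big|(\langle dy^a,dy^b\rangle_h)-I\big|+\sum_a(1-v_a)\Big).
\]
On $\{\vartheta\le2\}$ the map $y$ is a local diffeomorphism of bounded
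distortion. By \eqref{WZ}, the integral of
$|\nabla\vartheta|^2+|\nabla^2y|^2$ over this set is at most
$C_{\epsilon_0}\mu$. For $x\in\R^n$ define
\[
\theta_1(x)=\min\big(\{1\}\cup\vartheta(y^{-1}(x))\big),\qquad
N(x)=\Big(\sum_{y(q)=x}\min\{1,(2-\vartheta(q))_+\}^2\Big)^{1/2}.
\]
Locally only finitely many branches of $y^{-1}$ contribute. So both functions
are locally Lipschitz, and
$|\nabla\theta_1|^2+|\nabla N|^2\le C\sum|\nabla\vartheta(q)|^2$, summed over
the preimages in $\{\vartheta\le2\}$. Near infinity $N=1$ and $\theta_1\to0$.
By the area formula, $\theta=\min\{1,\theta_1+3|N-1|\}$ has the required
energy.

If $\theta(x)<1$, then $\theta_1(x)<1$ and $N(x)<\sqrt2$. So $x$ has exactly
one preimage $F(x)$ in $\{\vartheta\le1\}$, and
$\vartheta(F(x))\le\theta(x)$. By uniqueness, $F$ is locally a branch of
$y^{-1}$, and $F(S)=y^{-1}(S)\cap\{\vartheta\le1\}$ for $S\subset G$. The
remaining claims follow because $F^*h$ is the inverse of the matrix
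$(\langle dy^a,dy^b\rangle_h)$.
\end{proof}

Finally, let $\mathcal D_hW$ be the trace-free part of $h^{-1}\mathcal L_Wh$.
It depends only on the conformal class of $h$. We need the trace-free Korn
inequality \cite{Resh,Dain}: if $B\subset\R^n$ is a ball, $n\ge3$, and
$W\in H^1(B;\R^n)$, then there is a Euclidean conformal Killing field $P$ such
that $W-P$ has mean zero and
\begin{equation}\label{korn}
\|\nabla(W-P)\|_{L^2(B)}\le C\|\mathcal D_{\geuc}W\|_{L^2(B)}.
\end{equation}
The constant does not depend on the radius, and $P$ is a polynomial of degree
at most two. We fix $\epsilon_0=\epsilon_0(n)$ small enough for the absorption
in \eqref{absorb} below.

\section{Lipschitz Estimates}\label{sec-lip}

\subsection{Mixed capacity}

In the following quantity, each part of the boundary may be paid for either by
capacity or by area.

\begin{defn}
A pair $(\psi,\beta)$ of locally Lipschitz functions on $M$ is
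\emph{admissible} if $\psi\to0$ at infinity, $\beta\ge0$ has compact support,
and $\max\{\psi,\beta\}\ge1$ on $\partial M$. The \emph{mixed capacity} of $M$
is
\[
\cp^*(M)=\inf\Big\{\En(\psi)+\frac2{A_0}\int_M|\nabla\beta|\ :\
(\psi,\beta)\text{ admissible}\Big\}.
\]
\end{defn}

Thus $\cp^*\le\cp\le\madm$. Our first aim is to make all three nearly equal.
By an \emph{exterior domain} we mean a closed connected domain with smooth
boundary and bounded complement.

\begin{prop}\label{prop-flow}
Let $(M,g)\in\AF$ have $A(M)=A_0$ and $\madm\le2(1+\delta)$. Let
$0<\delta\le\tau\le1$, and put $\lambda=3\delta/\tau$. Then there are an
exterior domain $M'\subset M$ and a metric $g'$ on it such that
$(M',g')\in\AF$, $e^{-C\tau}g\le g'\le e^{C\tau}g$, and
\[
2-\lambda\le\cp^*(M',g')\le\madm(M',g')\le2+\lambda .
\]
\end{prop}

The proof is a variant of the discrete scheme behind Bray's conformal flow
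\cite{Bray}. We do not pass to a limit, so every manifold that occurs is
smooth. The first lemma supplies the conformal factor and the second moves the
boundary.

\begin{lem}\label{lem-v}
Let $(\psi,\beta)$ be admissible with $\En(\psi)<a_0$, and let $t>0$. There is
a smooth superharmonic function $0\le v\le1$ with zero normal derivative on
$\partial M$, such that $v+\beta\ge1-t$ on $\partial M$. Near infinity $v$ is
harmonic and $v=(a+o(1))|x|^{2-n}$, where $\En(v)\le a<a_0$.
\end{lem}

\begin{proof}
Let $K=\partial M\cap\{\psi\ge1\}$. If $K$ is empty, take $v=0$. Otherwise
multiply $\psi$ by a constant slightly larger than $1$, and choose a smooth
$\varrho\ge0$ which is positive on $K$ and supported in $\{\psi>1\}$. Let $v$
minimize $\int|\nabla v|^2+\Lambda\varrho(1-v)^2$ among functions vanishing at
infinity. Then $0\le v\le1$ and $-\Delta v=\Lambda\varrho(1-v)$, with Neumann
boundary condition. Multiplying this equation by $v$ shows that the minimum
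equals $\int\Lambda\varrho(1-v)=(n-2)\omega a$. Comparison with
$\min\{\psi,1\}$ gives $\En(v)\le a\le\En(\psi)<a_0$. As $\Lambda\to\infty$,
the nonnegative Neumann subsolution $1-v$ tends to zero in $L^2$ near $K$, and
hence uniformly on $K$.
\end{proof}

\begin{lem}\label{lem-hull}
Let $M\in\AF$ have $H<0$, and let $t>0$. There are a bounded set $\Omega$
containing a neighborhood of $\partial M$, with perimeter
$|\partial^*\Omega|\le A(M)+t^2$ in the interior of $M$, and an exterior domain
$M'\subset M\setminus\Omega$ whose boundary has $H<0$.
\end{lem}

\begin{proof}
For small $\eta>0$, minimize $|\partial^*\Omega|+\eta\vol(\Omega)$ among sets
which contain a fixed thin collar of $\partial M$ and lie inside a fixed large
coordinate sphere. The equidistant hypersurfaces of $\partial M$ and the large
coordinate spheres are strict barriers. So the minimizer touches neither
obstacle, and its perimeter tends to $A(M)$ as $\eta\to0$. The regular part of
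its boundary has $H=-\eta$. For $n\le7$ there is no singular part, and we
obtain $M'$ by moving the outer boundary slightly outward.

For general $n$ we recall Gromov's smoothing \cite{Gromov}, which is also used
in \cite{BZ}. Let $d$ be the distance to $\Omega$, let $d(x)>0$ be small, and
let $y\in\partial\Omega$ be nearest to $x$. A tangent cone at $y$ lies in a
half-space, so $y$ is a regular point. Bend a small piece of $\partial\Omega$
around $y$ slightly into $\Omega$, keeping $y$ fixed. The distance $d'$ to this
piece is smooth near $x$, and $d\le d'\le\operatorname{dist}(y,\cdot)$ with
equality at $x$. So at $x$ the eigenvalues of $\nabla^2d'$ are at most $2/d$,
and the Riccati equation gives $\Delta d'\le-\eta/2$. Therefore
\[
\nabla^2(d')^{-2n}=2n\,d^{-2n-1}\Big(\tfrac{2n+1}{d}\,\nabla d'\otimes\nabla d'-\nabla^2d'\Big)
\]
has trace at least $n\eta\, d^{-2n-1}$ on every hyperplane at $x$.

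The locally semiconvex function $d^{-2n}$ thus has Hessian with uniformly
positive trace on all hyperplanes, in the sense of support functions. This
condition is convex and strict. So it survives mollification in small charts
and Richberg's patching by regularized maxima (see \cite{HLP}). We obtain a
smooth uniform approximation of $d^{-2n}$ with the same property on a thin
shell $\{d_1\le d\le3d_1\}$. A regular level set near $\{d=2d_1\}$ has $H<0$
for the normal along which the function decreases. Let $M'$ be the closure of
the unbounded component of its complement.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop-flow}]
Let $M_1=M$ and $g_1=(1+t_0\phi)^{4/(n-2)}g$, with $0<t_0\le\tau$ so small that
the mass satisfies $m_1<2+3\delta$. Let $N$ be a large integer and $t=\tau/N$.
We construct nested exterior domains with metrics, $(M_k,g_k)\in\AF$, which
have $H<0$ and $A(M_k,g_k)\ge A_0$. Their masses satisfy $m_k\ge2$ by
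Theorem~\ref{thm-RPI}. We stop when $\cp^*(M_k,g_k)\ge2-\lambda$ or $k=N+1$.

If we have not stopped at step $k$, Lemma~\ref{lem-v} gives $v$ and $\beta$ on
$(M_k,g_k)$ with
\begin{equation}\label{gain}
a+2b<2-\lambda,\qquad\text{where } b=A_0^{-1}\int|\nabla\beta| .
\end{equation}
The metric $\tilde g=(1+tv)^{4/(n-2)}g_k$ has $\Sc\ge0$, $H<0$ and mass
$m_k+2ta$. Apply Lemma~\ref{lem-hull} to it to obtain $\Omega_k$ and $M_{k+1}$.
The function $v1_{\Omega_k}+\beta$ is at least $1-t$ on $\partial M_k$. So, in
the metric $g_k$,
\[
(1-t)A_0\le\int_{\partial^*\Omega_k}v+\int_{\Omega_k}|\nabla v|+bA_0 .
\]
The middle term is at most $C\vol_{g_k}(\Omega_k)^{1/2}$, since $\En(v)\le2$.
Also
\[
A(M_{k+1},\tilde g)\ge A(M_k,\tilde g)\ge\int_{\partial^*\Omega_k}(1+tv)^p-t^2
\ge A_0+pt\int_{\partial^*\Omega_k}v-t^2 .
\]
Together with $\tilde g\ge g_k$, these give
$A(M_{k+1},\tilde g)\ge(1+pts_k)A_0$, where
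\[
s_k=(1-b-e_k)_+,\qquad e_k=C\big(t+\vol_{g_k}(\Omega_k)^{1/2}\big).
\]
Put $g_{k+1}=(1+pts_k)^{-2/(n-1)}\tilde g$. Then $A(M_{k+1},g_{k+1})\ge A_0$
and
\[
m_{k+1}=(m_k+2ta)(1+pts_k)^{-2/p}.
\]

Each step changes the metric by a factor $e^{O(t)}$ and raises the mass by at
most $4t$. So $e^{-C\tau}g\le g_k\le e^{C\tau}g$ and $m_k\le9$ throughout.
Using $m_k\ge2$ and \eqref{gain}, we get
\[
m_{k+1}\le m_k+2t(a-2s_k)+Ct^2\le m_k-2t\lambda+Cte_k .
\]
By \eqref{masscap}, the capacity potential of $(M_k,g_k)$, extended by $1$ to
$M$, has $g$-energy at most $C$. The Sobolev inequality of the fixed manifold
$(M,g)$ then bounds $\vol_g(M\setminus M_k)$ independently of $k$ and $N$. The
sets $\Omega_k\subset M_k\setminus M_{k+1}$ are disjoint, so Cauchy--Schwarz
gives $\sum te_k=O(N^{-1/2})$. Hence
\[
m_{k+1}\le m_1-2kt\lambda+O(N^{-1/2}).
\]
For large $N$, reaching step $N+1$ would give $m_{N+1}<2$, since
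$2Nt\lambda=6\delta$. So we stop earlier, with
$\cp^*(M_k,g_k)\ge2-\lambda$ and $m_k\le2+3\delta\le2+\lambda$.
\end{proof}

\subsection{Finding one black hole}

In this subsection and the next, $M\in\AF$ is regular, $\lambda>0$ is small,
and
\begin{equation}\label{hyp}
2-\lambda\le\cp^*(M)\le\cp(M)\le\madm(M)\le2+\lambda .
\end{equation}
Then $(X,h)$ has mass at most $2\lambda$. We apply
Proposition~\ref{prop-chart} and identify $G$ with $F(G)$. A function supported
in $\{\theta\le\frac12\}$ is extended by zero both to $\R^n$ and to $X$.
Unmarked norms and integrals are Euclidean. On $G$ they are comparable to those
of $h$, and on $M$ we have $h\le g\le Ch$.

Put $\chi=\min\{1,(2-4\theta)_+\}$ and $\chi^\sigma=\chi\circ\sigma$. Note that
$\chi^\sigma=1$ near $o$. By \eqref{sob} and \eqref{double},
\begin{equation}\label{chi}
\|\nabla\chi\|_2^2+\|\nabla\chi\|_1+\int_XV^2|\nabla\chi^\sigma|_h^2\,dv_h\le C\lambda,
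\qquad |\{\chi\ne1\}|\le C\lambda^{\frac n{n-2}} .
\end{equation}
For $\ell>0$ write $V_\ell=(\ell/|x|)^{n-2}$.

\begin{lem}\label{lem-bubble}
Let $L$ be large in terms of $n$, and let $\lambda$ be small in terms of $n$
and $L$. After a translation of $\R^n$, there are $\ell\in[c,C]$ and a
Lipschitz function $0\le\zeta\le\chi$, equal to $1$ near infinity, such that
$\|\nabla\zeta\|_2^2\le C_L\lambda$ and, with $U=B_L\cap\{\zeta>0\}$,
\begin{gather}
\big|\ell\, V^{-\frac1{n-2}}-|x|\big|\le 1/L\quad\text{on }U,\label{bub-a}\\
\int_{U\setminus B_{\ell/2}}|V-V_\ell|^2+|\nabla(V-V_\ell)|^2\le C_L\lambda .\label{bub-b}
\end{gather}
The bounds on $\ell$ do not depend on $L$.
\end{lem}

\begin{proof}
\emph{Step 1: choice of origin.} We use the usual nonvanishing argument of
concentration compactness. Let $f=\chi\chi^\sigma(2\bar V-1)_+$. By
\eqref{chi}, $\|\nabla f\|_2\le C$. By \eqref{chi} and by \eqref{sob} for
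$\chi\bar V$, we have $|\{f>0\}|\le C$. So $\|f\|_{H^1(\R^n)}\le C$.

On $\partial M$ we have $f=\chi^2$, so the pair $(0,\,f^p+1-\chi^{2p})$ is
admissible. Now \eqref{hyp} and \eqref{chi} give
$\int f^{p-1}|\nabla f|\ge c$. Tile $\R^n$ by unit cubes $Q$, and put
$a_Q=\int_Qf^{p-1}|\nabla f|$. The Sobolev inequality gives
$a_Q\le C\|f\|^p_{H^1(Q)}$. Thus $\sum a_Q\ge c$ and $\sum a_Q^{2/p}\le C$.
Since $p>2$, some cube has $a_Q\ge c$. Place the origin at its center.

By \eqref{chi}, $\int_Qf^{p-1}|\nabla\bar V|\ge c$, while
$\int_G|\nabla\bar V|^2\le C$. Discard the parts of $Q$ where $f$ is very small
or $|\nabla\bar V|$ is very small or very large. This leaves a set $T\subset Q$
such that
\begin{equation}\label{T}
|T|\ge c,\qquad\text{and}\qquad \chi\chi^\sigma\ge c,\quad \tfrac12<V<1,\quad
c\le|\nabla V|\le C\quad\text{on }T.
\end{equation}

\emph{Step 2: a lower bound for $V$ off a small set.} We use a De Giorgi
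iteration. Let $a(s,r)=|B_r\cap\{\chi>0,\ V<s\}|$. If $0\le\eta\le1$ is
supported in $B_r$, testing $\Delta_hV=0$ with $\chi^2\eta^2(1/V-1/s)_+$ gives
\begin{equation}\label{cacc}
\int_{\{V<s\}}\chi^2\eta^2|\nabla\log V|^2\le C\lambda+C\|\nabla\eta\|_\infty^2\,a(s,r).
\end{equation}
For $\Lambda\ge1$, the function $\chi\min\{1,\Lambda^{-1}\log_+\frac1{2V}\}$
vanishes on $T$. So \eqref{cacc} and the Poincar\'e inequality give
$a(\frac12e^{-\Lambda},10L)\le C_L(\lambda+\Lambda^{-2})$. Put
\[
s_j=\tfrac12\exp(-\Lambda-1+2^{-j}),\qquad r_j=5L(1+2^{-j}),\qquad a_j=a(s_j,r_j).
\]
Let $\eta_j$ cut off between $B_{r_{j+1}}$ and $B_{r_j}$, and apply the Sobolev
inequality to $\chi\eta_j\min\{1,2^{j+1}\log_+(s_j/V)\}$. With \eqref{chi} and
\eqref{cacc}, this yields
\[
a_{j+1}\le C^{j+1}(\lambda+a_j)^{\frac n{n-2}}.
\]
Fix $\Lambda=\Lambda(n,L)$ large, so that $a_0$ is small. If $a_j>\lambda$ for
every $j$, the recursion forces $a_j\to0$, which is absurd. Hence
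$a(s,5L)\le\lambda$ for $s=\lim s_j$.

Let $B=B_{4L}$ and
\[
\zeta_0=\min\big\{1,\ K\chi\chi^\sigma\min\{1,\log_+(eV/s)\}\big\},
\]
with $K=K(n)$ chosen so that $\zeta_0=1$ on $T$. By \eqref{chi}, \eqref{cacc}
and the Poincar\'e inequality,
\begin{equation}\label{zeta0}
\|1-\zeta_0\|_{H^1(B)}\le C_L\sqrt\lambda,\qquad
w\le C_L\ \text{ on }U_0:=B\cap\{\zeta_0>0\}.
\end{equation}

\emph{Step 3: the reflected coordinate fields.} The reflection maps
$U_0\setminus\{o\}$ into $G$. There define $Y_a=\sigma^*\partial_a$ and
$k_{ab}=(h_{ab}-I_{ab})\circ\sigma$. The fields $Y_a$ commute. Since $\sigma$
is an isometry from $w^{-2}h$ to $h$,
\begin{equation}\label{Y}
h(Y_a,Y_b)=w^2(I_{ab}+k_{ab}),\qquad |\mathcal D_hY_a|\le C|\partial h|\circ\sigma .
\end{equation}
Change variables by $\sigma$, and use $w\le C_L$ and
Proposition~\ref{prop-chart}. This gives
\begin{equation}\label{k}
\|k\|_{L^{2^*}(U_0)}+\|\nabla k\|_{L^2(U_0)}+\|\mathcal D_hY_a\|_{L^2(U_0)}\le C_L\sqrt\lambda .
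\end{equation}
The fields $W_a=\zeta_0Y_a$ satisfy $|W_a|\le C_L$. They belong to $H^1(B)$,
because $|\nabla^hY_a|\le C|\partial h|\circ\sigma+C|\nabla w|$ is square
integrable and the point $o$ is removable.

Let $P_a$ be given by \eqref{korn}. The coordinate formula for the Lie
derivative gives
\[
|\mathcal D_{\geuc}W_a|\le C\big(|\mathcal D_hW_a|+\epsilon_0\theta|\nabla W_a|+|\partial h||W_a|\big).
\]
Since $\theta\le1$ and $\|\theta\|_{L^2(B)}\le C_L\sqrt\lambda$, we obtain
\begin{equation}\label{absorb}
\|\nabla(W_a-P_a)\|_{2}\le C\epsilon_0\|\nabla(W_a-P_a)\|_2
+C_L\sqrt\lambda\,(1+\|P_a\|_{C^1(B)}).
\end{equation}
The first term on the right is absorbed by the choice of $\epsilon_0$. All
norms on polynomials of bounded degree are equivalent, so
$\|P_a\|_{C^1(B)}\le C_L(1+\|W_a-P_a\|_2)$. For small $\lambda$ it follows that
\begin{equation}\label{WP}
\|W_a-P_a\|_{H^1(B)}\le C_L\sqrt\lambda,\qquad\|P_a\|_{C^1(B)}\le C_L .
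\end{equation}

Put $\rho=|P_1|^2$. By \eqref{Y}, $\zeta_0^2w^2=h(W_1,W_1)/(1+k_{11})$. Since
$W_1$ is bounded, the product rule, Proposition~\ref{prop-chart}, \eqref{k} and
\eqref{WP} give
\begin{equation}\label{rho}
\|\zeta_0^2w^2-\rho\|_{H^1(B)}\le C_L\sqrt\lambda .
\end{equation}
Likewise, using \eqref{Y} and $|[W_a,W_b]|\le C_L|\nabla\zeta_0|$, we find that
\begin{equation}\label{poly}
P_a\cdot P_b-\rho I_{ab}\qquad\text{and}\qquad[P_a,P_b]
\end{equation}
have norm at most $C_L\sqrt\lambda$ in $L^1(B)$. They are polynomials of
bounded degree, so the same holds in $C^2(B)$.

\emph{Step 4: identification of $\rho$.} By \eqref{T} and \eqref{rho}, for
small $\lambda$ there is $z\in T$ at which $\rho$ and $|\nabla\rho|$ lie in
$[c,C]$. These constants do not depend on $L$. We have $\rho\ge c$ on a ball
$B'$ of radius $c_L$ about $z$.

On $B'$ consider the metric for which the $P_a$ are orthonormal. By the bound
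on the brackets in \eqref{poly} and the Koszul formula, its curvature is at
most $C_L\sqrt\lambda$. By the other bound in \eqref{poly}, it is within
$C_L\sqrt\lambda$ of $q^{-2}\geuc$ in $C^2$, where $q=\sqrt\rho$. The formula
for the Schouten tensor of $q^{-2}\geuc$ now gives
\[
\Big|\nabla^2q-\frac{|\nabla q|^2}{2q}I\Big|\le C_L\sqrt\lambda\quad\text{on }B'.
\]
The left side vanishes for $q_0=\ell^{-2}|x-x_0|^2$. This function agrees with
$q$ to first order at $z$ if we choose
\[
\ell^2=\frac{4q(z)}{|\nabla q(z)|^2},\qquad x_0=z-\frac{2q(z)\nabla q(z)}{|\nabla q(z)|^2}.
\]
Note that $c\le\ell\le C$ and $|x_0|\le C$. Gronwall's inequality for
$(q,\nabla q)$ along rays from $z$ gives $|q-q_0|\le C_L\sqrt\lambda$ on $B'$.
So the coefficients of the polynomial $\rho-q_0^2$ are at most
$C_L\sqrt\lambda$. By \eqref{rho}, $D=\zeta_0^2w^2-q_0^2$ satisfies
$\|D\|_{H^1(B)}\le C_L\sqrt\lambda$.

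Let $\eta$ cut off between $B_{2L}$ and $B_{3L}$. For a large $K'=K'(n,L)$, put
\[
\zeta=\chi\cdot\big(1-\eta\min\{1,K'(1-\zeta_0+|D|)\}\big).
\]
Then $\|\nabla\zeta\|_2^2\le C_L\lambda$. On $B_{2L}\cap\{\zeta>0\}$ we have
$1-\zeta_0+|D|<1/K'$. So on this set
\[
w^2-q_0^2=\zeta_0^{-2}D+(\zeta_0^{-2}-1)q_0^2
\]
is at most $C_L/K'$ in absolute value, and it and its gradient have $L^2$ norm
at most $C_L\sqrt\lambda$. Move the origin to $x_0$, and recall that
$V=(w^2)^{-(n-2)/4}$. We get \eqref{bub-a} for large $K'$. Then \eqref{bub-b}
follows from the chain rule, since $w$ is bounded above and below on
$U\setminus B_{\ell/2}$.
\end{proof}

\subsection{Controlling the rest of the manifold}

So far we have only used admissible pairs with $\psi=0$. We now use two mixed
pairs. The first shows that the black hole just found carries almost all of the
capacity. The second turns this into a linear estimate.

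\begin{prop}\label{prop-global}
Assume \eqref{hyp} with $\lambda\le c$. After a translation of $\R^n$, there
are a number $\ell$ and a locally Lipschitz function $\Theta\ge\theta$ on
$\{|x|\ge1\}$, tending to $0$ at infinity, such that
\[
|\ell-1|^2+\int|\nabla\Theta|^2\le C\lambda,\qquad
|V-V_\ell|\le2\Theta\ \text{ on }\{\Theta<\tfrac18\}.
\]
\end{prop}

\begin{proof}
Apply Lemma~\ref{lem-bubble}. We write $o(1)$ for quantities bounded by a
function of $n,L,\lambda$ which tends to $0$ with $\lambda$.

\emph{Step 1: $\ell$ is close to $1$.} Put $\zeta_-=(2\zeta-1)_+$ and
$\zeta_+=\min\{1,2\zeta\}$. Let $\eta$ cut off between $B_{L/2}$ and $B_L$,
with $|\nabla\eta|\le C/L$. Let $b$ be the radial function which equals $1$ for
$|x|\le\ell+1/L$, vanishes for $|x|\ge\ell+2/L$, and is linear in between. Put
\[
\psi=(1-\eta\zeta_-)\phi,\qquad\beta=\zeta_+b .
\]
A point of $\partial M$ with $\psi<1$ lies in $U$ and has $\zeta_+=1$. There
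$b=1$ by \eqref{bub-a}. So the pair is admissible. On $M$ we have
$|\nabla\beta|_g\,dv_g\le2^p|\nabla\beta|_h\,dv_h$, and therefore
\[
A_0^{-1}\int_M|\nabla\beta|_g\,dv_g\le\ell^{n-1}+C/L+o(1).
\]
Next let
\[
\mathcal I=\frac1{(n-2)\omega}\int_M(1-\eta\zeta_-)^2|\nabla\phi|_g^2\,dv_g .
\]
By \eqref{double}, $|\nabla\phi|_g^2\,dv_g=4|\nabla\log(1+V)|_h^2\,dv_h$. The
difference $\cp(M)-\mathcal I$ is an integral over $U\cap M$. In it,
\eqref{bub-a} and \eqref{bub-b} allow us to replace $(V,h,\zeta_-)$ by
$(V_\ell,\geuc,1)$ with error $o(1)$. Since
\[
\frac1{(n-2)\omega}\int_{|x|\ge\ell}4|\nabla\log(1+V_\ell)|^2=2\ell^{n-2},
\]
we obtain $|\mathcal I-2+2\ell^{n-2}|\le C/L+o(1)$.

We have $\phi\le CL^{2-n}$ on $U\setminus B_{L/2}$, so
$\int_M\phi^2|\nabla(\eta\zeta_-)|^2\le C/L+o(1)$. Hence
$\En(\psi)\le\mathcal I+CL^{-1/2}+o(1)$. Now \eqref{hyp} gives
\[
2\le2-2\ell^{n-2}+2\ell^{n-1}+CL^{-1/2}+o(1).
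\]
As $\ell\ge c$, this bounds $1-\ell$ from above. The inequality
$\mathcal I\ge0$ bounds it from below. We conclude that
\begin{equation}\label{rough}
|\ell-1|+\mathcal I\le CL^{-1/2}+o(1).
\end{equation}
In particular we may assume that $V_\ell\le\frac34$ outside $B_2$, and that
$V<1$ on $U\setminus B_2$.

\emph{Step 2: a linear estimate outside $B_2$.} Fix a smooth function
$0\le\gamma\le1$ which vanishes on $B_2$ and equals $1$ outside $B_3$. Put
\[
u=\gamma\zeta(\bar V-V_\ell),\qquad \xi=\gamma\zeta u,\qquad e=\|\nabla u\|_2 .
\]
By Lemma~\ref{lem-bubble},
\begin{equation}\label{cut}
\int(\bar V-V_\ell)^2|\nabla(\gamma\zeta)|^2\le C_L\lambda,
\qquad\text{so}\qquad\|\nabla\xi\|_2\le e+C_L\sqrt\lambda .
\end{equation}
Using \eqref{bub-b} in $B_L$, and
$\int_{G\setminus B_L}|\nabla\bar V|^2\le C\mathcal I$ outside it, we get from
\eqref{rough} that
\begin{equation}\label{esmall}
e^2\le CL^{-1/2}+o(1).
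\end{equation}

Since $V_\ell$ is Euclidean harmonic, $\int\nabla V_\ell\cdot\nabla\xi=0$.
Therefore
\[
\Big|\int\langle\nabla V_\ell,\nabla\xi\rangle_h\,dv_h\Big|
\le C\|\theta\|_{2^*}\|\nabla V_\ell\|_{L^n(\R^n\setminus B_2)}\|\nabla\xi\|_2
\le C\sqrt\lambda\,\|\nabla\xi\|_2 .
\]
We also have the pointwise identity
\[
\langle\nabla(\bar V-V_\ell),\nabla\xi\rangle_h
=|\nabla u|_h^2-(\bar V-V_\ell)^2|\nabla(\gamma\zeta)|_h^2 .
\]
By \eqref{double}, $(1+V)^2d\phi=2\,dV$. Combining these facts with
\eqref{cut},
\[
\int_M\langle\nabla\phi,\nabla\xi\rangle_g\,dv_g
=2\int_X\langle\nabla\bar V,\nabla\xi\rangle_h\,dv_h\ge ce^2-C_L\lambda .
\]
So for a small $t=t(n)>0$, the function $\psi=\phi-t\xi$ satisfies
\[
\En(\psi)\le\cp(M)-ce^2+C_L\lambda .
\]

Let $\beta=(2\min\{1,4|u|+1-\zeta\}-1)_+$. This has compact support in $X$. A
point of $\partial M$ with $\xi\ne0$ must lie outside $B_L$. There
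$u\ge\zeta/4$, so $\beta=1$. Thus $(\psi,\beta)$ is admissible. By \eqref{sob},
$\int_M|\nabla\beta|_g\,dv_g\le Ce^p+C_L\lambda$. Now \eqref{hyp} gives
\[
ce^2\le Ce^p+C_L\lambda ,
\]
where $c$ and $C$ do not depend on $L$. By \eqref{esmall} and $p>2$, we can fix
$L=L(n)$ so that $Ce^p\le\frac12ce^2$ for all small $\lambda$. From now on all
constants are dimensional, and
\begin{equation}\label{elinear}
e^2\le C\lambda .
\end{equation}

\emph{Step 3: the value of $\ell$.} The function
\[
\varphi=\gamma^2\zeta^2\,\frac{1-\bar V}{1-V_\ell}
=\gamma^2\zeta^2-\frac{\gamma\zeta u}{1-V_\ell}
\]
vanishes on $\{V\ge1\}$ and tends to $1$ at infinity. So
\[
-\int\langle\nabla\bar V,\nabla\varphi\rangle_h\,dv_h=\tfrac12(n-2)\omega\cp(M).
\]
We have $\|u\|_{2^*}+\|1-\zeta\|_{2^*}\le C\sqrt\lambda$. With \eqref{cut} and
\eqref{elinear}, this shows that
\[
\nabla\varphi=\gamma\zeta\,(2\nabla\gamma+E_1),\qquad
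\gamma\zeta\nabla\bar V=\gamma\nabla V_\ell+E_2,\qquad \|E_i\|_2\le C\sqrt\lambda .
\]
The integral above is therefore within $C\sqrt\lambda$ of
$-\int\nabla V_\ell\cdot\nabla(\gamma^2)=(n-2)\omega\ell^{n-2}$. By
\eqref{hyp}, $|\ell-1|\le C\sqrt\lambda$.

Finally put
\[
\Theta=\theta+(1-\zeta)+\zeta\min\{|V-V_\ell|,\tfrac14\}.
\]
Outside $B_3$ we may replace $V$ by $\bar V$ in this formula. So the energy
bound follows from \eqref{bub-b} inside $B_3$, and from \eqref{cut} and
\eqref{elinear} outside it. The other assertions are immediate.
\end{proof}

\subsection{Proof of Theorem~\ref{thm-main}}

Scale so that $A(M)=A_0$. Let $\tau=c'\epsilon$ for a small $c'=c'(n)$, and put
$\lambda=4\delta/\tau$. If $c_n$ is small, then $\lambda\le\tau^2$. By
Proposition~\ref{prop-flow} and the approximation in Section~\ref{sec-double},
some exterior domain $M'\subset M$ carries a regular metric $g'$ which
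satisfies \eqref{hyp} and $e^{-C\tau}g\le g'\le e^{C\tau}g$. Apply
Proposition~\ref{prop-global} to $(M',g')$. On $\{\Theta\le4\tau\}$ we get
\begin{equation}\label{final}
|h-I|+\big|V-|x|^{2-n}\big|\le C\tau .
\end{equation}
Let $r_*=1+K\tau$ with $K=K(n)$ large. The points of $\{\Theta\le4\tau\}$ with
$|x|\ge r_*$ have $V<1$, so they lie in $M'$.

Choose a smooth $\tilde\Theta\ge0$, tending to $0$ at infinity, with
$|\tilde\Theta-\Theta|\le\tau$ and $\|\nabla\tilde\Theta\|_2^2\le C\lambda$. By
\eqref{sob}, the coarea formula and Sard's theorem, there is a regular value
$s\in(2\tau,3\tau)$, both of $\tilde\Theta$ and of its restriction to
$\{|x|=r_*\}$, such that
\[
|\{\tilde\Theta=s\}|\le C\left(\frac{\lambda}{\tau^2}\right)^{p/2}
\le C\left(\frac{\delta}{\epsilon^3}\right)^{\frac{n-1}{n-2}}.
\]
Let $E$ be the unbounded component of $\{|x|\ge r_*,\ \tilde\Theta\le s\}$. Put
$Z=\Msch\setminus r_*^{-1}E$ and $\Phi(x)=F(r_*x)$. The image of $\Phi$ is
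closed and contains a neighborhood of infinity, and \eqref{main} holds. Since
$g'=(1+V)^{4/(n-2)}h$, \eqref{final} gives
$e^{-C\tau}\gsch\le\Phi^*g\le e^{C\tau}\gsch$. So $(Z,\Phi)$ is an
$\epsilon$-chart when $c'$ is small. \qed

\section{Gromov--Hausdorff Distance}\label{sec-GH}

Removing a set with small boundary area may leave pockets which are far away in
the length metric. As in \cite{DS,Dong}, we discard these too. We use a
consequence of Santal\'o's formula. In a fixed bounded region of $\Msch$, and
for any hypersurface $S$,
\begin{equation}\label{crofton}
\vol\{(q,q'):\text{a minimizing geodesic from $q$ to $q'$ meets }S\}
\le\mathrm{const}\cdot|S| .
\end{equation}

\begin{proof}[Proof of Corollary~\ref{cor-GH}]
Rescale so that $m_0(M_j)=2$. Theorem~\ref{thm-main} gives
$\epsilon_j$-charts $(Z_j,\Phi_j)$ with $\epsilon_j\to0$ and
$|\partial Z_j|\to0$. Fix $\kappa>0$ and $D>1$, and consider the convex region
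$K=\{1\le|x|\le D+1\}$. Choose finitely many small balls in $K$ so that any
choice of one point $q_i$ from each has two properties. The $q_i$ are
$\kappa$-dense in $K$. Any two of them are joined by a chain of the $q_i$, with
steps of length at most $\kappa$, whose total length exceeds their distance by
at most $\kappa$.

By \eqref{crofton} and \eqref{Zsize}, for large $j$ we can choose the $q_i$ so
that the geodesics between them miss $\bar Z_j$, and so that all of $K$, apart
from a set of volume $o(1)$, is joined to every $q_i$ by a geodesic missing
$\bar Z_j$. Let $\Gamma$ be the union of the geodesics of length at most
$\kappa$ between the $q_i$. Let $d_j$ be the distance to $\Gamma$ in the length
metric of $\Msch\setminus Z_j$. Then $\vol(K\cap\{d_j>\kappa\})\to0$. By the
coarea inequality, there are $s_j\in(\kappa,2\kappa)$ and $D_j\in(D,D+1)$ for
which
\[
Z_j'=Z_j\cup\{d_j>s_j,\ |x|<D_j\}
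\]
has $\mathcal H^{n-1}(\partial Z_j')\to0$.

In $\Msch\setminus Z_j'$, every point with $|x|\le D$ is joined to $\Gamma$ by
a path of length at most $2\kappa$. So the length distance between two such
points exceeds their Schwarzschild distance by at most $7\kappa$. Add to $Z_j'$
the bounded components of its complement. By \eqref{Zsize}, its volume and its
trace on the horizon still tend to zero. In particular the component containing
$\Gamma$ is the one that remains.

Now let $\kappa\to0$ and $D\to\infty$ slowly with $j$. The inclusions of
$\Msch\setminus Z_j'$ into $\Msch$ are then pointed measured Gromov--Hausdorff
approximations. Take $E_j=\Phi_j(\Msch\setminus Z_j')$,
$\Sigma_j=\Phi_j(\partial\Msch\setminus Z_j')$ and
$\Sigma_j'=\Phi_j(\partial Z_j')$.
\end{proof}

\section{Further Remarks}

\subsection{Examples with a bump near the horizon}

The examples for Theorem~\ref{thm-sharp} have a bump of amplitude $\alpha$ and
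radius $\rho$ at distance about $\alpha$ from the horizon. The bump has mass of
order $\alpha^2\rho^{n-2}$, but it also enlarges the horizon. So it contributes
only $\alpha^3\rho^{n-2}$ to $\madm-m_0$.

\begin{example}\label{ex}
Fix a smooth function $b\ge0$, supported in $B_1$ and not identically zero. The
tensor
\[
k=(\Delta b-\partial_2^2b)\,dx_1^2-(\Delta b-\partial_1^2b)\,dx_2^2
\]
satisfies $\partial_i\partial_jk_{ij}-\Delta\operatorname{tr}k=0$. Fix also a
smooth positive superharmonic function $\Gamma$ which equals $|x|^{2-n}$
outside $B_2$ and has $\Delta\Gamma<0$ on $\bar B_1$. Let $0<\alpha\le c$, let
$|z|=1+\alpha$, and let $\rho$ be small in terms of $\alpha$. Put
\[
h_{ij}=I_{ij}+\alpha k_{ij}\Big(\frac{x-z}\rho\Big),\qquad
v=C_1\alpha^2\,\Gamma\Big(\frac{x-z}\rho\Big),
\]
\[
u=1+v+|x|^{2-n}\big(1+v(x/|x|^2)\big).
\]
For a suitable $C_1=C_1(n)$, the manifold $M=\{|x|\ge1\}$ with
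$g=u^{4/(n-2)}h$ lies in $\AF$, has outer-minimizing minimal boundary, and
satisfies
\begin{equation}\label{exdef}
\madm\le(1+C\alpha^3\rho^{n-2})\,m_0 .
\end{equation}
\end{example}

\begin{proof}
Outside $B_\rho(z)$, the metric $h$ is Euclidean and $u$ is superharmonic. On
$B_\rho(z)$ we have $|\Sc_h|\le C\alpha^2\rho^{-2}$, because the linear term
vanishes. There we also have $-\Delta_hv\ge cC_1\alpha^2\rho^{-2}$,
$|\Delta_h(u-v)|\le C/\rho$ and $u\le3$. So $\Sc_g\ge0$ if $C_1$ is large and
$\rho$ is small. Near the unit sphere, $g$ is invariant under inversion. So
$\partial M$ is totally geodesic.

As $\rho\to0$, $g\to\gsch$ smoothly away from $z$. Hence the spheres
$\{|x|=r\}$, $r>1$, are strictly mean convex outside $B_{\alpha/2}(z)$. (Near
$r=1$, use that $H=0$ and $\partial_rH>0$ on $\partial M$.) Suppose a connected
component $S$ of an area-minimizing enclosure surrounds the unit ball and
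differs from $\partial M$. Its point farthest from the origin must lie in
$B_{\alpha/2}(z)$. So $S$ crosses the shell
$B_{3\alpha/4}(z)\setminus B_{\alpha/2}(z)$, and by the monotonicity formula it
has area at least $c_\alpha$ there. Radial projection onto the horizon does not
increase $\gsch$-area, and on this shell it decreases area by a definite
factor. Small balls about $z$ have small projections. Thus
$|S|\ge A_0+c'_\alpha-o(1)>|\partial M|$, a contradiction. So $\partial M$ is
outer-minimizing.

Put $\mu=C_1\alpha^2\rho^{n-2}$, so that $v(0)=\mu|z|^{2-n}$. Then
$\madm=2(1+\mu+v(0))$. On $\partial M$ we have $u=2(1+v)$, and $v$ has mean
$v(0)$ there. By Jensen's inequality, $m_0\ge2(1+v(0))^2$. Hence
$\madm-m_0\le2\mu(1-|z|^{2-n})\le C\mu\alpha$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-sharp}]
Use Example~\ref{ex} with $\alpha=K\epsilon$, where $K=K(n)$ is large. Define
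$\rho$ by $\delta=C\alpha^3\rho^{n-2}$, with $C$ as in \eqref{exdef}. It is
enough to find $\kappa=\kappa(n)>0$ such that, for small $\rho$, no
$\epsilon$-chart has $|\partial Z|\le\kappa\rho^{n-1}$. Suppose that
$(Z,\Phi)$ is such a chart. Below, $o(1)$ refers to $\rho\to0$ with $\epsilon$
fixed, and constants do not depend on $K$ or $\kappa$. Since $m_0\to2$, we may
take $Z\subset\Msch(2)$ at the cost of doubling $\epsilon$.

Let $E$ be the image of $\Phi$, and put $\Psi=\Phi^{-1}$ and
$S=\Phi(\partial Z)$. Call a curve in $M$ \emph{clear} if it misses $S$. Let
$s$ be the $\gsch$-distance to the unit sphere, which we call height. Put
$f=s\circ\Psi$ on $E$ and $f=0$ elsewhere. Then $f$ is locally
$(1+C\epsilon)$-Lipschitz on $M\setminus S$, vanishes on
$\partial M\setminus S$, and tends to infinity at infinity. Along bounded
segments, $g$-length and $\gsch$-length differ by $o(1)$. The first three steps
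show that the bump cannot be discarded along with the neck.

\emph{Step 1: an integral bound.} The radial rays are clear except for a set of
directions of measure $o(1)$. On a clear ray, $f\le s+C\epsilon$ for $s\le3$.
So the first height $T$ at which $f=2$ satisfies $T\ge2-C\epsilon$. Let $r(s)$
be the area radius in $\Msch$. Integrating over the clear directions,
\[
\int r(T)^{n-1}\le(1+o(1))\,|\{f=2\}|\le(1+C\epsilon)\,\omega\, r(2)^{n-1}.
\]
The function $r^{n-1}$ is convex with positive derivative at $2$, so
$\int|T-2|\le C\epsilon$. Moving along the ray from height $T$ gives
$f\ge s-C\epsilon-C|T-2|$ for $s\le2$. Hence
\begin{equation}\label{L1}
\int_{\{s\le2\}}(s-f)_+\le C\epsilon .
\end{equation}

\emph{Step 2: a pointwise bound.} Let $J(t)$ be the integral of $s$ over a
$\gsch$-ball of radius $r_0$ centered at height $t$. Fix $r_0=r_0(n)\le1/20$ so
small that $J'\ge c$ on $[\frac12,2]$. Call a point $q$ with
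$|s(q)-1|\le\frac1{10}$ \emph{good} if its radial ray is clear and the
geodesics from $q$ to all of $B(q,r_0)$, apart from a set of volume $\epsilon$,
are clear. By \eqref{crofton}, the points of this shell that are not good have
volume $o(1)$.

Let $q$ be good. On the union of these clear geodesics, $f$ has oscillation at
most $3r_0$, so \eqref{L1} forces $f\ge\frac12$ there. They therefore lie in
$E$, and $\Psi$ maps them into $B(\Psi(q),(1+C\epsilon)r_0)$. The map $\Psi$ is
injective with Jacobian $1+O(\epsilon)$. Integrating $f$ over their union and
using \eqref{L1}, we get $J(s(q))\le J(f(q))+C\epsilon$. So
$f(q)\ge s(q)-C\epsilon$.

\emph{Step 3: descent to the bump.} Let $B=B_{\Lambda\rho}(z)$, where
$\Lambda=\Lambda(n)$ is large enough to accommodate the configuration in
Step~4. Let $z+\nu_0$ be the point at height $1$ on the ray through $z$. For
each vector $\nu$ with $|\nu-\nu_0|\le\epsilon$, the points $y\in B$ for which
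$[y,y+\nu]$ is not clear have volume at most $C\rho|S|\le C\kappa\rho^n$. By
averaging, we can choose $\nu$ so that $y+\nu$ is good for all $y\in B$ outside
a set of volume $o(\rho^n)$. These segments have length at most
$1-s(z)+C\epsilon$. So for large $K$,
\begin{equation}\label{covered}
f(y)\ge s(z)-C\epsilon\ge\alpha/2
\end{equation}
for all $y\in B$ outside a set of volume $C\kappa\rho^n$.

\emph{Step 4: the bump is not flat.} The function
$\int k_{11}\,dx_1=\sum_{j\ge3}\partial_j^2\int b\,dx_1$ is not identically
zero. So there are $n+2$ points $y_0,\dots,y_{n+1}$ in general position in
$\R^n$ such that, among the segments joining them, only $[y_0,y_1]$ meets
$\bar B_1$, and the tangential component of $k$ has nonzero integral along that
segment. These conditions hold uniformly as the $y_i$ range over small fixed
balls $D_i$.

Let $l_{ij}$ be the distances between these points in the metric
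$\geuc+\alpha k$. Then $l_{01}$ differs from its Euclidean value by an amount
between $c\alpha$ and $C\alpha$, and the others differ by $O(\alpha^2)$. The
Cayley--Menger determinant vanishes on the distances of any $n+2$ points of
$\R^n$. In general position, its derivative with respect to $l_{01}$ is
nonzero. So its value on the $l_{ij}$ has size at least $c\alpha$.

The pairs of points in $\R^n$ at distance at most $C\rho$ whose segment meets a
hypersurface $\Sigma$ have measure at most $C\rho^{n+1}|\Sigma|$. We apply this
to $S$ and to $\partial Z$. A clear segment in $B$ with an endpoint satisfying
\eqref{covered} lies in $E$, and its image under $\Psi$ has length at most
$C\rho$. Also $\Psi$ changes volumes by a bounded factor. So if
$\kappa=\kappa(n)$ is small, we can choose $y_i\in D_i$ such that the points
$x_i=z+\rho y_i$ satisfy \eqref{covered}, all segments $[x_i,x_j]$ are clear,
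and all segments $[\Psi(x_i),\Psi(x_j)]$ miss $\partial Z$.

Map the first family of segments by $\Psi$ and the second by $\Phi$, and
compare lengths. At scale $\rho$, the conformal factors of $g$ and $\gsch$ are
constant up to $O(\alpha^2)+o(1)$. So the Euclidean distances
$|\Psi(x_i)-\Psi(x_j)|$ are proportional to the $l_{ij}$, up to a relative
error $C(\epsilon+\alpha^2)$. Their Cayley--Menger determinant vanishes, and
hence $c\alpha\le C(\epsilon+\alpha^2)$. This is false for $\alpha=K\epsilon$
when $K$ is large and $\epsilon$ is small.
\end{proof}

\subsection{Contrasting with the symmetric case and with Positive Mass Stability}

The theorem of \cite{LS} also describes the neck, which Theorem~\ref{thm-main}
discards. Without symmetry the neck need not be round. Mantoulidis and Schoen
\cite{MS} showed that every metric of positive curvature on $S^2$ is the
horizon of manifolds arbitrarily close to equality in \eqref{penrose}. We
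measure distances inside the image of $\Phi$ because a discarded region may
contain shortcuts, as the drawstrings of Kazaras and Xu \cite{KX} show for
manifolds of small mass.

For a manifold of small mass $m$, Wang and Zhang \cite[Theorem 1.2]{WZ} obtain
distortion $\epsilon$ after removing a set with boundary area
$C(m/\epsilon^2)^{(n-1)/(n-2)}$. By Theorem~\ref{thm-sharp}, a horizon costs
exactly one more power of $\epsilon$.

\subsection{Open problems}

Theorem~\ref{thm-sharp} shows that \eqref{main} is sharp when $\delta$ is small
in terms of $\epsilon$. We do not claim that it is sharp when $\delta$ is
comparable to $\epsilon^3$, and we prove nothing for larger $\delta$. In
rotational symmetry, the estimate of \cite{LS} has distortion $O(\sqrt\delta)$.
It is natural to ask whether, for all $\delta\le c_n\epsilon^2$, there is an
$\epsilon$-chart with $|\partial Z|\le C_n\delta\epsilon^{-2}A(M)$. We also do
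not address the Intrinsic Flat conjecture of \cite{LS}, in which nothing is
excised.

\end{document}
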